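\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Lifting commuting matrices]{Lifting commuting matrices:
three matrices for every prime, and Murphy's law for four}
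\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$ we construct three commuting matrices over $\F_p$,
of size $O(p)$, with no commuting lifts to $\Z/p^2$. This removes the
arithmetic hypothesis from a theorem of De Clercq. In the other direction,
three commuting matrices over a perfect field of characteristic $p$ always
lift to some local ring in which $p\neq0$. For four matrices this fails:
we prove Murphy's law up to retraction for the complete local rings of the
Hilbert scheme of points of $\Aff^4$. It was known for $\Aff^{16}$, and
dimension four is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Rings are commutative. A \emph{lift} of a tuple of commuting matrices over a
field $k$ to a local ring $A$, whose residue field contains $k$, is a tuple of
commuting matrices over $A$ that reduces to it.

\subsection*{Known results}
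Two commuting matrices over $k$ lift along every surjection of rings $A\to k$
(Singla; see \cite[\S3]{DC}).

De Clercq \cite{DC} found four commuting matrices over $\F_2$ that do not lift
to $\Z/4$, and three over $\F_3$ that do not lift to $\Z/9$. For $p\geq5$ he
found three matrices that do not lift to $\Z/p^2$, assuming that $x^3+x+1$ has
a root of even order in $\overline\F_p$ whose Teichm\"uller lift is not a root
modulo $p^2$. He verified this hypothesis for $p<10^9$. His bound on the size
of the matrices is $O(p^9)$.

The case of three matrices over $\F_2$ is left open in \cite{DC}. It can be
deduced from work of Scavia \cite[Theorem~1.7 and \S3]{Sc}, who shows that
mod~$2$ representations of groups with three-dimensional Poincar\'e duality,
such as $\Z^3$, always lift modulo $4$.

Failure to lift modulo $p^2$ does not exclude lifts to ramified rings; see
\cite{La}. The strongest result we know for general rings is due to Jelisiejew
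\cite{J2}: the Hilbert scheme of points $\Hilb(\Aff^{16}_\Z)$ satisfies Vakil's
Murphy's law \cite{Va} up to retraction. This gives sixteen commuting matrices
in characteristic $p$ that lift to no ring in which $p\ne0$. Farkas,
Pandharipande and Sammartano \cite{FPS} adapted his method to $\Aff^{12}$ to
find irrational components. In dimension four it was known that the Hilbert
scheme is nonreduced \cite{J3}, and that the torus-fixed locus of the Quot
scheme satisfies Murphy's law \cite{Sch}. Schmiermann \cite[\S1]{Sch} asks for
the least $d$ for which the Hilbert or Quot scheme of $\Aff^d$ itself satisfies
Murphy's law, possibly up to retraction.

\subsection*{New results}
The first theorem removes De Clercq's hypothesis and makes the size linear
in $p$.

\begin{thm}\label{thm:odd}
Let $p$ be any odd prime.
\begin{enumerate}
\item[(a)] There are three commuting nilpotent matrices over $\F_p$ that do not
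lift to $\Z/p^2$. For $p\geq5$ their size is at most $48p$.
\item[(b)] There is a finite-dimensional graded algebra $\F_p[x,y,z]/I$ that is
not the reduction of any flat $\Z/p^2$-algebra.
\end{enumerate}
\end{thm}

The second theorem limits how badly three matrices can behave.

\begin{thm}\label{thm:three}
Let $k$ be a perfect field of characteristic $p$. Any three commuting matrices
over $k$ lift to an Artin local ring $(A,\m)$ with residue field $k$ such that
$p\neq0$ in $A$ and $\m^p=0$. For $p=2$ one can take $A=W_2(k)$.
\end{thm}

For $p=2$ this is a new proof of the consequence of \cite{Sc} mentioned above.
For odd $p$ the statement is new.

To state the third theorem, let $k$ be any field, and let $A$ range over Artin
local rings with residue field $k$. For a scheme $Y$ and $\eta\in Y(k)$, let
$\Def_\eta(A)$ be the set of points of $Y(A)$ that reduce to $\eta$. An ideal
$I$ of finite colength in a polynomial ring over $k$ is a $k$-point of a
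Hilbert scheme over $\Z$, so this also defines $\Def_I$.

\begin{thm}\label{thm:four}
Let $Y$ be an affine scheme of finite type over $\Z$, and let $\eta\in Y(k)$.
There are an ideal $I\subset k[x_1,x_2,y_1,y_2]$ of finite colength, supported
at the origin, and natural transformations
\[
\Def_\eta\longrightarrow\Def_I\longrightarrow\Def_\eta
\]
whose composite is the identity.
\end{thm}

This is Murphy's law up to retraction for $\Hilb(\Aff^4_\Z)$, at the level of
complete local rings.

\begin{cor}\label{cor:four}
For every prime $p$ and every $e\geq1$ there are four commuting nilpotent
matrices over $\F_p$ that lift to a local ring $A$ of residue characteristic
$p$ if and only if $p^e=0$ in $A$.
\end{cor}

Adding the identity to these matrices gives, for every $p$, a mod $p$
representation of the absolute Galois group $\widehat\Z^4$ of
$\mathbb C((t_1))\cdots((t_4))$ with no lift to any local ring of
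characteristic zero, however ramified.

\begin{cor}\label{cor:class}
Fix a prime $p$ and an integer $d\geq1$.
\begin{enumerate}
\item[(a)] Every commuting $d$-tuple over $\F_p$ lifts to $\Z/p^2$ if and only
if $d\le2$ or $(d,p)=(3,2)$.
\item[(b)] Every commuting $d$-tuple over $\F_p$ lifts to some local ring in
which $p\ne0$ if and only if $d\le3$.
\item[(c)] For $d\le 3$, the integer $p$ is nonzero in every local ring of every
Hilbert or Quot scheme of points of $\Aff^d_\Z$. Hence these schemes do not
satisfy Murphy's law, even up to retraction, and four variables is the minimum
in Theorem~\ref{thm:four}.
\end{enumerate}
\end{cor}

We do not know whether three commuting matrices always lift to a domain of
characteristic zero, nor whether the exponent in Theorem~\ref{thm:three} is
optimal for $p\geq5$. No proof below uses a computer.

\section{Graded lifts}

Let $S$ be a polynomial ring over $k$, graded by an abelian group so that the
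variables are homogeneous. For a ring $A$, let $S_A$ be the polynomial ring
over $A$ in the same variables. If $(A,\m)$ is Artin local with residue field
$k$, a \emph{lift} of a finite-dimensional $S$-module $M$ is an $S_A$-module
$M'$, free over $A$, with an isomorphism $M'/\m M'\cong M$. Graded lifts are
defined in the same way. The following lemma is proved in \cite[\S4]{DC} for
$\Z^d$-gradings.

\begin{lemma}\label{lem:graded}
Let $k=\F_p$. If a finite-dimensional graded $S$-module lifts to $\Z/p^2$, then
it has a graded lift to $\Z/p^2$.
\end{lemma}

\begin{proof}
Lift the matrices $X_i$ of the variables to homogeneous matrices $\tilde X_i$
of the same degrees, and write $[\tilde X_i,\tilde X_j]=pC_{ij}$. The matrices
$\tilde X_i+pH_i$ commute if and only if $C_{ij}+[H_i,X_j]+[X_i,H_j]=0$ over
$\F_p$. A solution remains a solution when each $H_i$ is replaced by its
homogeneous component of degree $\deg X_i$.
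\end{proof}

Now suppose that the grading group is $\Z$ or $\Z^2$, ordered componentwise,
and that the degree of each variable is a standard basis vector. Write
$M_{\le D}$ for the quotient of $M$ by $\bigoplus_{v\not\le D}M_v$. The next
lemma recovers a lift of a module from a lift of its syzygy module.

\begin{lemma}\label{lem:syz}
Let $0\to U\to F\to N\to0$ be the first step of a graded free resolution of a
finitely generated module $N$, all of whose terms are generated in degrees
$\le D$. Assume $\Ext^1_S(N,S)=\Ext^2_S(N,S)=0$. Let $F_A$ be the free
$S_A$-module with the same basis as $F$.

For every graded lift $U'$ of $U_{\le D}$ to $A$, the inclusion
$U_{\le D}\to F_{\le D}$ lifts to a graded map $U'\to (F_A)_{\le D}$. Its
cokernel is a graded lift of $N_{\le D}$. Up to isomorphism, this lift does not
depend on the chosen map.
\end{lemma}

\begin{proof}
Write a bar for truncation, and let $M$ be $U$ or $N$. For a free module $P$
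generated in degrees $\le D$ we have $\Hom(P,\bar F)_0=\Hom(P,F)_0$. Hence
$\Ext^1(M,\bar F)_0=\Ext^1(M,F)_0=0$. The kernel of $M\to\bar M$ has no nonzero
map of degree $0$ to $\bar F$, so $\Ext^1_S(\bar M,\bar F)_0=0$ as well. If
$M'$ is a graded lift of $\bar M$, flatness gives
$\Ext^1_{S_A}(M',\bar F)_0=0$. Since $\m\bar F_A$ has a finite filtration with
quotients $\bar F$, we get
\begin{equation}\label{eq:ext}
\Ext^1_{S_A}(M',\m\bar F_A)_0=0 .
\end{equation}

For $M'=U'$, this shows that $U'\to\bar F$ lifts to
$\iota\colon U'\to\bar F_A$. The map $\iota$ is injective modulo $\m$, so it is
split injective over $A$, and its cokernel $N'$ is a lift of $\bar N$. Let
$\iota'$ be another choice. By \eqref{eq:ext} for $M'=N'$, we have
$\iota'-\iota=h\iota$ for some graded map $h\colon\bar F_A\to\m\bar F_A$. The
automorphism $1+h$ identifies the two cokernels.
\end{proof}

\section{Proof of Theorem \ref{thm:odd}}

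Put $(q,m)=(p,2)$ if $p\geq5$, and $(q,m)=(9,4)$ if $p=3$. In both cases $q$ is
a power of $p$, $q\geq2m$, and $p^2\nmid\binom q{m-1}$.

\subsection{A sequence that does not lift}
Define $g\colon\Z\to\F_p$ by $g(n)=\binom n{m-1}$, and let $\tau$ be the shift
operator on sequences. Then $(\tau-1)^mg=0$ and $(\tau-1)^{m-1}g\ne0$. So
$g,\tau g,\dots,\tau^{m-1}g$ is a basis of the space of sequences killed by
$(\tau-1)^m$. Such a sequence is determined by any $m$ consecutive values.
Therefore the infinite matrix $(g(i+j))_{i,j\in\Z}$ has rank $m$, and all its
contiguous $m\times m$ blocks are invertible. Since $\tau^q-1=(\tau-1)^q$, the
sequence $g$ has period $q$.

\begin{lemma}\label{lem:seq}
There is no lift $\tilde g\colon\Z\to\Z/p^2$ of $g$ such that $\tau^q\tilde g$
is a scalar multiple of $\tilde g$ and
$\det(\tilde g(n+i+j))_{0\le i,j\le m}=0$ for all $n$.
\end{lemma}

\begin{proof}
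Suppose $\tilde g$ exists. For each $n$ there is a unique monic polynomial
$P_n$ of degree $m$ such that $P_n(\tau)\tilde g$ vanishes at $n,\dots,n+m-1$.
The determinant condition says that it also vanishes at $n+m$. So $P_n=P$ is
independent of $n$, and $P\equiv(\tau-1)^m\pmod p$. The sequences
$\tilde g,\dots,\tau^{m-1}\tilde g$ are linearly independent, so $P$ generates
the annihilator of $\tilde g$. Thus $\tau^q$ is a scalar in
$R=(\Z/p^2)[\tau]/(P)$.

Put $u=\tau-1$. Then $1,u,\dots,u^{m-1}$ is a basis of $R$, and $u^m\in pR$.
Hence $pu^m=u^{2m}=0$, and
\[
\tau^q=\sum_{j=0}^{m-1}\binom qju^j .
\]
The coefficient of $u^{m-1}$ is nonzero, a contradiction.
\end{proof}

\subsection{The module}
We use a periodic version of the placed matrices of \cite{DC}. For $w\in\Z^3$
put $|w|=w_1+w_2+w_3$ and
\[
I(w)=\{i\in\Z:-w_1-w_3\le 2i\le w_2\},\qquad
J(w)=\{j\in\Z:w_3\le2j\le4m-w_1-w_2\}.
\]
Let $M_w\subset\F_p^{J(w)}$ be the span of the columns
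$(g(i+j))_{j\in J(w)}$ for $i\in I(w)$. It is zero unless $0\le|w|\le4m$. If
$w\le w'$, then $I(w)\subset I(w')$ and $J(w')\subset J(w)$, so coordinate
projection maps $M_w$ to $M_{w'}$. Let $x,y,z$ act by the projections from
$M_w$ to $M_{w+e_1},M_{w+e_2},M_{w+e_3}$. These maps commute.

Translation of $w$ by $(0,2,-2)$ shifts $I(w)$ by $1$ and $J(w)$ by $-1$.
Translation by $(-2q,2q,0)$ shifts $I(w)$ by $q$ and fixes $J(w)$. Neither
changes the entries $g(i+j)$. Let $\Lambda$ be the lattice spanned by these two
vectors. Identifying translates gives a $\Z^3/\Lambda$-graded module
\[
M=\bigoplus_{w\in\Z^3/\Lambda}M_w ,
\]
on which $x,y,z$ are nilpotent.

For each $n$ there are $4q$ classes with $|w|=n$, of which $q$ have any given
parities of $(w_2,w_3)$. We have $\dim M_w\le\min(\#I(w),\#J(w),m)$. So these
classes contribute at most $2q\min(n+1,\,4m-n+1,\,2m)$ to $\dim M$. Summing
over $n$ gives
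\[
\dim M\le 8qm(m+1),
\]
which is $48p$ when $p\geq5$.

\begin{proof}[Proof of Theorem \ref{thm:odd}(a)]
Suppose that $M$ lifts to $\Z/p^2$. By Lemma~\ref{lem:graded} it has a
$\Z^3/\Lambda$-graded lift $\tilde M$. Put
\[
s(i,a)=(-2i-a,\,2i,\,a),\qquad t(j,b)=(4m-2j-b,\,b,\,2j).
\]
Modulo $\Lambda$ we have $s(i,a)\equiv s(0,a+2i)$ and
$t(j,b)\equiv t(0,b+2j)$. The classes of $s(0,a)$ and $t(0,b)$ have period $2q$
in $a$ and in $b$.

At $w=s(0,a)$ and at $w=s(0,a)+e_3=s(0,a+1)+e_1$ we have $I(w)=\{0\}$ and
$\#J(w)\geq m$. So these $M_w$ are lines, spanned by column $0$, and the maps
$x,z$ between them are isomorphisms. Hence there are generators
$v_a\in\tilde M_{s(0,a)}$, lifting column $0$, such that
\[
zv_a=xv_{a+1}\qquad(a\in\Z).
\]
Similarly, $J(w)=\{0\}$ and $M_w=\F_p$ at $w=t(0,b)$ and at
$w=t(0,b)-e_1=t(0,b+1)-e_2$. So there are functionals $f_b$ on
$\tilde M_{t(0,b)}$, lifting the coordinate, such that
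\[
f_b\circ x=f_{b+1}\circ y\qquad(b\in\Z).
\]
Each family is determined by any one of its members. Therefore
$v_{a+2q}=\mu v_a$ and $f_{b+2q}=\mu'f_b$ for constants $\mu,\mu'$. The
sequence
\[
\tilde g(n)=f_{2n}(x^{4m}v_{2n})
\]
is defined because $s(0,2n)+4me_1=t(n,0)$. It lifts $g$, and
$\tau^q\tilde g=\mu\mu'\tilde g$.

Suppose $s(i,a)\le t(j,b)$. The difference is $(4m-\alpha-\beta,\beta,\alpha)$,
where $\alpha=2j-a$ and $\beta=b-2i$. The two relations above give
\begin{equation}\label{eq:entry}
f_{b+2j}\bigl(x^{4m-\alpha-\beta}y^\beta z^\alpha\,v_{a+2i}\bigr)
=\tilde g(i+j).
\end{equation}
Now take $w=(-2n,2m,2n)$. Then $s(i,2n)\le w\le t(j,2m)$ for $0\le i\le m$ and
$n\le j\le n+m$. By \eqref{eq:entry}, the corresponding $(m+1)\times(m+1)$
matrix $(\tilde g(i+j))$ factors through $\tilde M_w$, which is free of rank
$m$. So its determinant vanishes. This contradicts Lemma~\ref{lem:seq}.
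\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}(b)]
Grade $M$ by $|w|$, and let $S=\F_p[x,y,z]$. Let $0\to U\to F\to M\to0$ begin a
minimal graded free resolution, with $F=\bigoplus_{i=1}^rS(-d_i)$. Choose
$D\geq4m$ that bounds the degrees of all generators in the resolution. Since
$M$ has finite length, $\Ext^i_S(M,S)=0$ for $i<3$.

Put $N=r(D+1)$ and $\mu_i=x^{i(D+1)}y^{(r-i)(D+1)}z^{d_i}$. The least common
multiple of any two of these monomials has degree greater than $N+D$. So the
map $\mu=(\mu_1,\dots,\mu_r)\colon F\to S$, which raises degrees by $N$, is
injective in degrees $\le D$. Let
\[
I=\mu(U)+(x,y,z)^{N+D+1}.
\]

A flat $\Z/p^2$-algebra reducing to $S/I$ would give a lift of the module
$S/I$, and hence a graded lift. By Nakayama's lemma the graded lift is cyclic,
so it is $S_{\Z/p^2}/I'$ for a graded ideal $I'$. Up to a shift,
$I'_{\le N+D}$ is a graded lift of $U_{\le D}$. Lemma~\ref{lem:syz} then gives
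a lift of $M$, contradicting (a).
\end{proof}

\section{Proof of Theorem \ref{thm:three}}

Let $O=W(k)$ be the ring of Witt vectors. For a triple $X=(X_1,X_2,X_3)$ of
$n\times n$ matrices, with indices taken modulo $3$, put
\[
C_i=[X_{i+1},X_{i+2}],\qquad \W(X)=\tr(X_1X_2X_3)-\tr(X_1X_3X_2).
\]
We use two standard identities, the second being the Jacobi identity:
\begin{equation}\label{eq:basic}
d\W=\sum_i\tr(C_i\,dX_i),\qquad\sum_i[X_i,C_i]=0 .
\end{equation}
The first says that the commuting triples are the critical points of $\W$.

\begin{prop}\label{prop:trace}
Let $X_1,X_2,X_3\in M_n(O[t])$ commute modulo $J=(p,t^p)$. Then the coefficient
of $t$ in $\W(X)$ is divisible by $p^2$.
\end{prop}

For $p=2$ this is a matrix form of Scavia's trace identity
\cite[Theorem~1.7]{Sc}. The exponent $p$ was suggested by Hesselholt's results
on the $K$-theory of truncated polynomial rings \cite{He}. The proof uses
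neither.

\begin{proof}
Let $\fa=(p^2,t^{p+1})$. Let $\varphi$ be the endomorphism of $O[t]$ that is
the Witt vector Frobenius on $O$ and sends $t$ to $t^p$. Write $U^{[p]}$ for
the entrywise $p$-th power of a matrix $U$, and put
\[
\W_p(X)=\tr\bigl((X_1X_2X_3)^p\bigr)-\tr\bigl((X_1X_3X_2)^p\bigr).
\]
Steps 1 and 2 show that
$\varphi(\W(X))\equiv\W(X^{[p]})\equiv\W_p(X)\pmod\fa$. Step 3 shows that the
coefficient of $t^p$ in $\W_p(X)$ is divisible by $p^2$. Together they prove
the proposition.

\medskip\noindent
\emph{Step 1.} The matrices $\varphi(X_i)$ commute modulo $(p,t^{p^2})$, and
$X_i^{[p]}\equiv\varphi(X_i)\pmod p$. By the first identity in
\eqref{eq:basic},
\[
\W(X^{[p]})\equiv\W(\varphi(X))=\varphi(\W(X))\pmod\fa.
\]

\medskip\noindent
\emph{Step 2.} We work on $(O[t]^n)^{\otimes p}$, whose standard basis is
indexed by words of length $p$. Let $\sigma$ be the cyclic shift and write
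$\hat U=U^{\otimes p}$. Then $\hat U$ commutes with $\sigma$, and
$\tr(\sigma\hat U)=\tr(U^p)$. Let $e$ be the projection onto the constant
words, and let $f=1-e$. Thus $\sigma e=e\sigma=e$.

The nonconstant words form free $\sigma$-orbits. So there is an integer-valued
function $r$ on words, zero on constant words, with
$r(\sigma^{-1}\omega)\equiv r(\omega)+1\pmod p$ for nonconstant $\omega$. As a
diagonal matrix it satisfies
\[
re=er=0,\qquad \sigma r\sigma^{-1}\equiv r+f\pmod p.
\]
For an operator $B$ commuting with $\sigma$, define $D(B)$ by multiplying the
$(\omega,\omega')$ entry of $fBf$ by the least nonnegative residue of
$r(\omega)-r(\omega')$ modulo $p$. Then $D(B)$ commutes with $\sigma$, and
\begin{equation}\label{eq:D}
D(B)\equiv[r,fBf]\pmod p,\qquad
\tr\bigl((\sigma-1)D(B)\bigr)=\tr(\sigma fBf).
\end{equation}
The second formula holds because the multiplier is $0$ at $(\omega,\omega)$ and
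$1$ at $(\sigma^{-1}\omega,\omega)$. For $n\times n$ matrices $Y,U$ define
\[
K(Y)=(\sigma-1)D(\hat Y)+e\hat Yf,\qquad
\Theta(Y,U)=\tr\bigl(K(Y)\hat U\bigr).
\]

We claim that, for arbitrary matrices $Y_1,Y_2,Y_3$,
\begin{equation}\label{eq:cyclic}
\tr\bigl((Y_1Y_2Y_3)^p\bigr)\equiv
\tr\bigl(Y_1^{[p]}Y_2^{[p]}Y_3^{[p]}\bigr)
+\sum_i\Theta(Y_i,Y_{i+1}Y_{i+2})\pmod{p^2}.
\end{equation}
The left side is the sum of the eight terms
$\tr(\sigma\epsilon_1\hat Y_1\epsilon_2\hat Y_2\epsilon_3\hat Y_3)$ with
$\epsilon_i\in\{e,f\}$. If some $\epsilon_i$ is $e$, then $\sigma$ can be
omitted. The pattern $eee$ gives the first term on the right. In each of the
six mixed patterns there is exactly one cyclic position where $e$ is followed
by $f$. So these patterns give
$\sum_i\tr(e\hat Y_if\hat Y_{i+1}\hat Y_{i+2})$. The pattern $fff$ gives
$\tr(\sigma B)$, where $B=B_1B_2B_3$ and $B_i=f\hat Y_if$.

Since $(\sigma-1)e=0$, the remaining terms on the right of \eqref{eq:cyclic}
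add up to $\tr((\sigma-1)B')$, where
\[
B'=D(B_1)B_2B_3+B_1D(B_2)B_3+B_1B_2D(B_3)\equiv[r,B]\equiv D(B)\pmod p.
\]
The diagonal entries of $(\sigma-1)(B'-D(B))$ are divisible by $p$, vanish on
constant words, and are constant on $\sigma$-orbits. So its trace is divisible
by $p^2$. By \eqref{eq:D},
$\tr((\sigma-1)B')\equiv\tr(\sigma B)\pmod{p^2}$. This proves
\eqref{eq:cyclic}.

Next, modulo $p$ we have
$D(\hat Y)\equiv[r,\hat Y]-r\hat Ye+e\hat Yr$ and
$(\sigma-1)r\hat Ye=(\sigma r\sigma^{-1}-r)\hat Ye\equiv f\hat Ye$. Since
$e\hat Yf-f\hat Ye=[e,\hat Y]$, it follows that
\begin{equation}\label{eq:inner}
K(Y)\equiv[h,\hat Y]\pmod p,\qquad\text{where } h=(\sigma-1)r+e.
\end{equation}
Also $K(Y)$ commutes with $\sigma$. So for a scalar $s$ and a matrix $G$,
\begin{equation}\label{eq:taylor}
\Theta(Y,U+sG)\equiv\Theta(Y,U)
+ps\tr\bigl(K(Y)(G\otimes U^{\otimes(p-1)})\bigr)\pmod{s^2}.
\end{equation}

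Put $U_i=X_{i+2}X_{i+1}$ and write $C_i=t^pG_i+pH_i$. Apply \eqref{eq:cyclic}
to $(X_1,X_2,X_3)$ and to $(X_1,X_3,X_2)$. Then apply \eqref{eq:taylor} with
$s=p$ and with $s=t^p$. Modulo $\fa$ we get
\begin{align*}
\W_p(X)-\W(X^{[p]})
&\equiv\sum_i\bigl(\Theta(X_i,U_i+C_i)-\Theta(X_i,U_i)\bigr)\\
&\equiv pt^p\sum_i\tr\bigl(K(X_i)(G_i\otimes U_i^{\otimes(p-1)})\bigr).
\end{align*}
The last sum matters only modulo $(p,t)$. There $X_iU_i$ and $U_iX_i$ both
equal $P=X_1X_2X_3$. By \eqref{eq:inner} the sum is therefore congruent to
\[
\tr\Bigl(h\cdot\Bigl(\sum_i[X_i,G_i]\otimes P^{\otimes(p-1)}\Bigr)\Bigr).
\]
The Jacobi identity gives $\sum_i[X_i,G_i]\equiv0\pmod p$. Hence
$\W_p(X)\equiv\W(X^{[p]})\pmod\fa$.

\medskip\noindent
\emph{Step 3.} Write a dot for $d/dt$. The ideal $J$ is stable under this
derivation. We have
\[
\frac1p\frac{d}{dt}\W_p(X)=\sum_i\tr\Bigl(\dot X_i\Bigl(
(U_i+C_i)\bigl(X_i(U_i+C_i)\bigr)^{p-1}-U_i(X_iU_i)^{p-1}\Bigr)\Bigr).
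\]
Modulo $J^2$ only the terms linear in $C_i$ remain. So
\begin{equation}\label{eq:deriv}
\frac1p\frac{d}{dt}\W_p(X)\equiv\sum_{a+b=p-1}\beta(P^a,P^b)\pmod{J^2},
\qquad \beta(V,V')=\sum_i\tr(\dot X_iVC_iV').
\end{equation}

Let $V,V'$ be products of the matrices $X_l$, and put $E_i=VC_iV'$. The Jacobi
identity gives $\sum_i[X_i,E_i]\equiv0\pmod{J^2}$. Differentiating
$[X_i,X_l]\equiv0$ gives $[\dot X_i,X_l]\equiv[\dot X_l,X_i]\pmod J$. Hence,
modulo $J^2$,
\[
\beta(X_lV,V')-\beta(V,V'X_l)=\sum_i\tr([\dot X_i,X_l]E_i)
\equiv\sum_i\tr([\dot X_l,X_i]E_i)
=\tr\Bigl(\dot X_l\sum_i[X_i,E_i]\Bigr)\equiv0 .
\]
So the $p$ terms of the sum in \eqref{eq:deriv} are congruent to each other
modulo $J^2$. Each lies in $J$, and $p\in J$, so the sum lies in
$J^2=(p^2,pt^p,t^{2p})$. The coefficient of $t^{p-1}$ on the left of
\eqref{eq:deriv} is therefore divisible by $p^2$. It equals the coefficient of
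$t^p$ in $\W_p(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Lift the entries of the three matrices arbitrarily to $O$, and add an
independent variable $u_a$ to each entry. Then $\W$ becomes an element of
$O[u]$, and its partial derivatives $\partial_a\W$ are the entries of the
commutators. Let $\n$ be the ideal generated by the $u_a$, and put
\[
A=O[u]\big/\bigl((\partial_a\W)_a+(p^2)+p\n+\n^p\bigr).
\]
This is an Artin local ring with residue field $k$ and $\m^p=0$, and the triple
lifts to it. We must show that $p\ne0$ in $A$.

Suppose not. Then there is a vector field $\xi=\sum_a\xi_a\partial_a$, with
$\xi_a\in O[u]$, such that
\begin{equation}\label{eq:xi}
\xi\W\equiv p\pmod{(p^2)+p\n+\n^p}.
\end{equation}
Since $1,\dots,p-1$ are invertible in $k$, there is a tuple $\gamma$ of
polynomials in $k[t]$ with $\gamma(0)=0$ and
$\dot\gamma_a\equiv\xi_a(\gamma)\pmod{t^{p-1}}$. Put
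$F_a=(\partial_a\W)(\gamma)\in k[t]$, so that $F_a(0)=0$. We have
\[
\xi\partial_a\W=\partial_a(\xi\W)-\sum_b(\partial_a\xi_b)\,\partial_b\W,
\]
and $\partial_a(\xi\W)\in(p)+\n^{p-1}$ by \eqref{eq:xi}. Therefore
\[
\dot F_a\equiv-\sum_b(\partial_a\xi_b)(\gamma)\,F_b\pmod{t^{p-1}}.
\]
If all $F_a$ are divisible by $t^j$, with $1\le j\le p-1$, this shows that they
are all divisible by $t^{j+1}$. So they are all divisible by $t^p$.

Lift $\gamma$ to $O[t]$, keeping $\gamma(0)=0$. We obtain a triple $X$ that
commutes modulo $(p,t^p)$. As $p$ divides each $(\partial_a\W)(0)$, the
coefficient of $t$ in $\W(X)$ is
\[
\sum_a\dot\gamma_a(0)\,(\partial_a\W)(0)\equiv(\xi\W)(0)\equiv p\pmod{p^2}.
\]
This contradicts Proposition~\ref{prop:trace}.

If $p=2$, then $\m^2=0$. The quotient of $A$ by a complement of the line $2A$
in the $k$-vector space $\m$ is $W_2(k)$.
\end{proof}

\section{Proof of Theorem \ref{thm:four}}

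Let $S=k[x_1,x_2,y_1,y_2]$, graded by $\deg x_i=(1,0)$ and $\deg y_i=(0,1)$.
Let $B$ be the local ring of $Y$ at the image of $\eta$. An element of
$\Def_\eta(A)$ is a ring map $B\to A$ that lifts $\eta\colon B\to k$.

We first encode $Y$ in the graded lifts of a module $T$. We then place the
second syzygy module of $T$ inside an ideal $I$, and show that the negative
tangent vectors at $I$ come from changes of coordinates. This gives a
retraction of $\Def_I$ onto the graded deformations. The last step is
Jelisiejew's method of trivial negative tangents \cite{J1,J2}. The shape of $I$
is modelled on the ideals $(x,y)^{n_1}+(z,w)^{n_2}+(xz-yw)$ of Satriano and
Staal \cite{SS}.

\subsection{Encoding the scheme in a graded module}

\begin{prop}\label{prop:T}
There are an integer $d\geq1$ and a graded $S_B$-module $T_B$, free of finite
rank over $B$ and concentrated in degrees between $(0,0)$ and $(d,d)$, with the
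following property. There is a map, natural in $A$, from isomorphism classes of
graded lifts of $T=T_B\otimes_Bk$ to $\Def_\eta(A)$, which sends
$T_B\otimes_{\eta'}A$ to $\eta'$ for every $\eta'\in\Def_\eta(A)$.
\end{prop}

\begin{proof}
\emph{Incidences.} We use von Staudt's construction, as in Mn\"ev's
universality theorem. Introduce variables for intermediate results, and
duplicate variables where necessary. This presents $Y$ with coordinates
$t_0=1,t_1,\dots,t_r$ and equations of the forms
\[
t_i=t_j,\qquad t_l=t_i+t_j,\qquad t_l=t_it_j,
\]
where $0,i,j,l$ are distinct in the last two forms. In $B^{r+1}$, with basis
$e_0,\dots,e_r$, consider the following finite list:
\begin{itemize}
\item the vectors $e_i$, $e_i+e_j$ ($i\ne j$), $\sum_ie_i$ and
$t=\sum_it_ie_i$;
\item the covectors $e_i^*$ and $e_i^*-e_j^*$ ($i\ne j$);
\item for each sum equation, the covector $e_l^*-e_i^*-e_j^*$;
\item for each product equation, the vector $u=e_0+e_j+t_i(e_i+e_l)$ and the
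covectors $t_ie_0^*-e_i^*$ and $t_ie_j^*-e_l^*$.
\end{itemize}
Call a vector $v$ and a covector $f$ \emph{incident} if $f(v)=0$ in $B$.

Suppose the images over $k$ of these vectors and covectors are lifted to $A$,
so that all incidences persist. We disregard unit multiples. Choose the basis
in which the $e_i$ and $\sum e_i$ lift to themselves. Then the $e_i^*$ also
lift to themselves, so every coordinate that is zero over $B$ is zero in the
lift. It follows in turn that $e_i^*-e_j^*$, then $e_i+e_j$, then
$e_l^*-e_i^*-e_j^*$ lift to themselves. So the lift $(1,t_1',\dots,t_r')$ of
$t$ satisfies the linear equations of $Y$.

For a product equation, both of its covectors kill both $t$ and $u$. Incidence
with $t$ forces the first to lift to $t_i'e_0^*-e_i^*$. Then $u$ lifts to
$e_0+e_j+t_i'(e_i+e_l)$, and so the second covector lifts to
$t_i'e_j^*-e_l^*$. Hence $t_l'=t_i't_j'$. Thus $(t_i')$ is a point of
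$\Def_\eta(A)$.

\medskip\noindent
\emph{Two families of operators.} Let $\alpha$ range over the listed vectors
and a symbol $*$. Let $\beta$ range over the listed covectors and $*$. Put
$V=\bigoplus V_{\alpha\beta}$, where $V_{**}=B^{r+1}$, where $V_{vf}=0$ if $v$
and $f$ are incident, and where $V_{\alpha\beta}=B$ in all other cases. Let
$\pi_\alpha$ and $\pi^\beta$ be the projections onto
$\bigoplus_\beta V_{\alpha\beta}$ and $\bigoplus_\alpha V_{\alpha\beta}$.
Define operators $a_v$ and $b_f$ by the following components, all others being
zero:
\begin{align*}
a_v&\colon\quad V_{v*}\xrightarrow{\ v\ }V_{**},\qquad
V_{vf}\xrightarrow{\ f(v)\ }V_{*f}\quad\text{for $f$ not incident to $v$};\\
b_f&\colon\quad V_{**}\xrightarrow{\ f\ }V_{*f},\qquad
V_{v*}\xrightarrow{\ 1\ }V_{vf}\quad\text{for $v$ not incident to $f$}.
\end{align*}
Each member of the family $\{\pi_\alpha,a_v\}$ commutes with each member of the
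family $\{\pi^\beta,b_f\}$.

Suppose the images over $k$ of these operators are lifted to a free $A$-module
$V'$, so that the two families still commute with each other. Denote the lifts
by the same letters. If $E$ lifts a projection, replace it by the unique
idempotent of $A[E]$ congruent to $E$ modulo the nilpotent ideal $(E^2-E)$.
This is natural in $A$ and preserves the commutation.

Now $V'_{\alpha\beta}=\pi_\alpha\pi^\beta V'$ is a free module lifting
$V_{\alpha\beta}\otimes k$. The maps
\[
\pi_*a_v\colon V'_{v*}\to V'_{**},\qquad \pi^fb_f\colon V'_{**}\to V'_{*f}
\]
give lifts of $v$ and $f$, up to units. Their composite also equals
$\pi_*a_v\pi^fb_f$, so it factors through $V'_{vf}$. That module is zero when
$v$ and $f$ are incident. So all incidences persist, and we obtain a point of
$\Def_\eta(A)$.

\medskip\noindent
\emph{The module.} Rename the two families $a_1,\dots,a_d$ and $b_1,\dots,b_d$,
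adding zero operators if necessary. Let $T_B$ be the quotient of
$(V\otimes_BS_B)_{\le(d,d)}$ by the relations
\begin{equation}\label{eq:T}
x_1^ix_2^{d-i}w=x_2^d\,a_iw,\qquad y_1^iy_2^{d-i}w=y_2^d\,b_iw
\qquad(w\in V,\ 1\le i\le d).
\end{equation}
In degrees other than $(d,d)$ these relations just eliminate some monomials, so
the quotient is a direct sum of copies of $V$. In degree $(d,d)$ the quotient
is $V$ modulo the images of the $[a_i,b_j]$, which is $V$. So $T_B$ is free
over $B$.

In any graded lift $T'$ of $T$, multiplication by $x_2^d$, $y_2^d$ and
$x_2^dy_2^d$ maps $V'=T'_{(0,0)}$ isomorphically onto $T'_{(d,0)}$,
$T'_{(0,d)}$ and $T'_{(d,d)}$. So \eqref{eq:T} defines lifts of the $a_i$ and
$b_j$ to $V'$. Computing $x_1^ix_2^{d-i}y_1^jy_2^{d-j}w$ in two ways gives
$[a_i,b_j]=0$. This yields the required point of $\Def_\eta(A)$. For
$T'=T_B\otimes_{\eta'}A$, the point is $\eta'$.
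\end{proof}

\subsection{The ideal}
Let $F_\bullet$ be the Koszul resolution of $T_B$, with
$F_i=S_B\otimes_B\bigwedge^iB^4\otimes_BT_B$. Its terms are generated in degrees
between $(0,0)$ and $D=(d+2,d+2)$. Let $\Omega_1\subset F_0$ and
$\Omega_2\subset F_1$ be the syzygy modules. The resolution splits over $B$ in
each degree, so these modules commute with base change. We use the same letters
for their reductions to $k$.

Write $F_1=\bigoplus_{i=1}^\rho S_B(-\alpha_i)$. Put $L=d+4$, choose an odd
integer $N\geq\rho L+3$, and put $n=N+L$. Define
\[
E=\{0,2,4,\dots,N-3,N\},\qquad
\theta=\sum_{m\in E}(x_1y_1)^m(x_2y_2)^{N-m}.
\]
The lexicographic leading monomial of $\theta$ is $\mu_0=(x_1y_1)^N$. For
$1\le i\le\rho$, let $\mu_i$ be the monomial of degree $(N+2,N+2)+\alpha_i$ in
which $x_1$ has exponent $iL$ and $y_1$ has exponent $0$. For $1\le i<j$, the
least common multiple of $\mu_i$ and $\mu_j$ has $x$-degree at least $N+2+L$.
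That of $\mu_0$ and $\mu_i$ has $y$-degree at least $2N+2$. Therefore:
\begin{equation}\label{eq:apart}
\text{no monomial of degree $\le(n+1,n+1)$ is divisible by two of }
\mu_0,\dots,\mu_\rho .
\end{equation}

Let $\mu=(\mu_1,\dots,\mu_\rho)\colon F_1\to S_B$. This map raises degrees by
$(N+2,N+2)=(n,n)-D$. With $\fx=(x_1,x_2)$ and $\fy=(y_1,y_2)$, put
\[
I_0=\fx^{n+1}+\fy^{n+1},\qquad I_B=I_0+(\theta)+\mu(\Omega_2)\subset S_B .
\]
By \eqref{eq:apart}, in degrees $\le(n,n)$ the monomial multiples of
$\theta,\mu_1,\dots,\mu_\rho$ have distinct leading monomials. So
$S_B\theta\oplus F_1\to S_B$ is split injective over $B$ in these degrees.
Hence $S_B/I_B$ is free of finite rank over $B$.

Let $I\subset S$ be the ideal obtained from $I_B$ by base change to $k$, and
let $Q=S/I$. Base change of $I_B$ defines the first transformation
$\Def_\eta\to\Def_I$. Note that
\begin{equation}\label{eq:low}
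Q_{(b,c)}=(S/\theta S)_{(b,c)}\qquad
\text{if }(b,c)\le(n,n)\text{ and }\min(b,c)\le N+1 .
\end{equation}

\begin{lemma}\label{lem:level}
The socle of $Q$ is concentrated in degree $(n,n)$.
\end{lemma}

\begin{proof}
The module $Q$ has a submodule isomorphic to a shift of $(\Omega_1)_{\le D}$,
with quotient $Q'=S/(I_0+(\theta,\mu_1,\dots,\mu_\rho))$. It suffices to treat
these two modules. The first embeds in $(F_0)_{\le D}$, whose socle lies in the
top degree.

Represent a nonzero homogeneous element of $Q'$ by a polynomial $h$ whose
leading monomial $\nu$ is divisible by no $\mu_i$. Suppose that $h$ has
$x$-degree less than $n$ and that $x_1h=x_2h=0$ in $Q'$. Then
$\mu_i\mid x_1\nu$ and $\mu_j\mid x_2\nu$ for some $i,j\geq0$. Both divide
$x_1x_2\nu$, so $i=j$ by \eqref{eq:apart}. Then $\mu_i\mid\nu$, a
contradiction. The same argument applies to the $y$-degree.
\end{proof}

\subsection{Tangent vectors}
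The tangent space of $\Def_I$ is $\Hom_S(I,Q)$. Every $k$-derivation of $S$
induces an element of it.

\begin{prop}\label{prop:tnt}
Let $\psi\colon I\to Q$ be $S$-linear and homogeneous of degree
$v=(v_1,v_2)\ne0$, with $v_1+v_2\le0$. Then $\psi$ is induced by a linear
combination of the derivations $\partial_{x_i}$, $\partial_{y_j}$,
$y_j\partial_{x_i}$, $x_i\partial_{y_j}$ that have degree $v$.
\end{prop}

\begin{proof}
Some component of $v$ is negative. If $\psi$ vanishes on $I_0$, its image is a
graded submodule of $Q$ that is zero in degree $(n,n)$. Then $\psi=0$ by
Lemma~\ref{lem:level}. So it suffices to show that $\psi$ agrees with such a
derivation on $I_0$.

If both components of $v$ are negative, $\psi$ kills the generators of $I_0$
for degree reasons. The rest of the proof uses only $\theta$, $I_0$ and
\eqref{eq:low}, which are symmetric in $x$ and $y$. So assume $v=(-i,j)$ with
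$i\geq1$ and $0\le j\le i$. Then $\psi$ kills $\fy^{n+1}$, as does every map of
degree $v$. We may also assume $i\le n+1$ and $j\le n$, since otherwise $\psi$
kills $\fx^{n+1}$ too.

In calculations we dehomogenize by $x_2=y_2=1$, and write $x=x_1$ and $y=y_1$.
Then $\theta$ becomes $G(xy)$, where $G(z)=\sum_{m\in E}z^m$.

\medskip\noindent
\emph{Case $i\geq2$.} We first show that $G$ divides no polynomial $c-c'z^i$
with $c\ne0$. If $GH=c-c'z^i$, then $i\geq N$ and $\deg H\le L+1<N-1$. We have
\[
(1-z^2)G=1-z^{N-1}+z^N-z^{N+2}.
\]
Multiplying $GH$ by $1-z^2$ and reducing modulo $z^{N-1}$ gives $H=c(1-z^2)$.
But then $GH$ has four nonzero terms, a contradiction.

The relations among the monomial generators of $\fx^{n+1}$ are generated by
linear ones, and \eqref{eq:low} applies in degrees $(n+1-i,j)$ and $(n+2-i,j)$.
So the restriction of $\psi$ to $\fx^{n+1}$ comes from an $S$-linear map
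$\tilde\psi\colon\fx^{n+1}\to S/\theta S$. Let $P,P'\in S_{(n+1-i,j)}$
represent the images of $x_1^{n+1}$ and $x_2^{n+1}$. After dehomogenizing,
$G(xy)$ divides $P-x^{n+1}P'$.

Give $x$ weight $1$ and $y$ weight $-1$, so that $G(xy)$ has weight $0$. All
terms of $P$ have weight at most $n+1-i$, with equality only for $x^{n+1-i}$.
All terms of $x^{n+1}P'$ have weight at least $n+1-i$, with equality only for
$x^{n+1}y^i$. Hence $G(xy)$ divides each component of $P$ of weight less than
$n+1-i$. It also divides $x^{n+1-i}(c-c'(xy)^i)$ for some $c'\in k$, where $c$
is the coefficient of $x^{n+1-i}$ in $P$. So $c=0$, and $\theta$ divides $P$.

For $h\in\fx^{n+1}$ we get $x_1^{n+1}\tilde\psi(h)=hP=0$ in $S/\theta S$. Since
$x_1\nmid\theta$, it follows that $\tilde\psi=0$.

\medskip\noindent
\emph{Case $i=1$.} Here $j\in\{0,1\}$ and $Q_{(n,j)}=S_{(n,j)}$. For
$0\le s\le n+1$ write
\[
\psi(x_1^sx_2^{n+1-s})=x^s\sum_{\kappa=0}^j\Psi_\kappa(s)\,y^\kappa ,
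\]
where $\Psi_\kappa(s)$ is a Laurent polynomial in $x$ with exponents in
$[-s,n-s]$. Let $\Gamma$ represent $\psi(\theta)$.

For $0\le l\le L+1$, the element $x_1^lx_2^{L+1-l}\theta$ lies in $\fx^{n+1}$.
We evaluate $\psi$ on it in two ways. By \eqref{eq:low} in degree $(n,N+j)$,
\[
\sum_{m\in E}\sum_{\kappa=0}^jx^{l+m}\Psi_\kappa(l+m)\,y^{m+\kappa}
=x^l\,\Gamma+H_l\,G(xy)
\]
for some $H_l$ of $y$-degree at most $j$. The exponents $m+\kappa$ are all
distinct. Comparing coefficients of $y^{m+\kappa}$ gives
\[
\Psi_\kappa(l+m)=x^{-m}\,[y^{m+\kappa}]\Gamma+x^{-l}\,[y^\kappa]H_l ,
\]
which is a function of $m$ plus a function of $l$.

Fix $\kappa$. For $0\le l\le L$, the difference
$\Delta_l=\Psi_\kappa(l+m+1)-\Psi_\kappa(l+m)$ is therefore independent of
$m\in E$. Since $E$ has gaps of lengths $2$ and $3$, we have
$\Delta_{l+2}=\Delta_l$ and $\Delta_{l+3}=\Delta_l$ whenever the indices are in
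range. As $L\geq3$, all the $\Delta_l$ have a common value $\Delta$. Every
integer in $[0,n]$ has the form $l+m$ with $0\le l\le L$ and $m\in E$. So
\[
\Psi_\kappa(s)=\Psi_\kappa(0)+s\Delta\qquad(0\le s\le n+1).
\]

The exponents of $\Delta=\Psi_\kappa(1)-\Psi_\kappa(0)$ are at least $-1$, and
those of $\Delta=\Psi_\kappa(n+1)-\Psi_\kappa(n)$ are at most $0$. Hence
$\Delta=c_\kappa x^{-1}-c'_\kappa$ with $c_\kappa,c'_\kappa\in k$. The exponents
of $\Psi_\kappa(0)$ are nonnegative, and those of $\Psi_\kappa(n+1)$ are
negative. This forces $\Psi_\kappa(0)=(n+1)c'_\kappa$. Thus
\[
x^s\Psi_\kappa(s)=c_\kappa\,s\,x^{s-1}+c'_\kappa\,(n+1-s)\,x^s .
\]
In other words, $\psi$ agrees on $\fx^{n+1}$ with
$\sum_\kappa y_1^\kappa y_2^{j-\kappa}
(c_\kappa\partial_{x_1}+c'_\kappa\partial_{x_2})$.
\end{proof}

\subsection{Retraction onto graded deformations}

\begin{prop}\label{prop:retract}
There is a natural retraction of $\Def_I$ onto the subfunctor of
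$\Z^2$-graded ideals.
\end{prop}

\begin{proof}
Choose monomials that form a basis of $Q$. The locus in $\Hilb(\Aff^4_\Z)$
where they form a basis of the quotient is an affine open subscheme $\Spec C$;
see \cite{HS}. The ring $C$ is generated by the coefficients $c_{\nu\nu'}$ that
express a monomial $\nu$ in terms of the basis monomials $\nu'$. It is
$\Z^2$-graded by $\deg c_{\nu\nu'}=\deg\nu'-\deg\nu$. A point $C\to A$ is a
graded ideal if and only if it kills $C_v$ for all $v\ne0$. A tangent vector of
degree $v$ at $I$ is a derivation $C\to k$ that kills $C_w$ for all $w\ne v$.

Call $v$ \emph{negative} if $v_1+v_2<0$, or if $v_1+v_2=0$ and $v_1<0$. This
defines a total order on the group $\Z^2$. Let $\mathcal T^-$ be the span of
the tangent vectors of negative degree. By Proposition~\ref{prop:tnt} it has a
basis $\delta_1,\dots,\delta_\ell$ chosen among the $\partial_{x_i}$,
$\partial_{y_j}$ and $y_j\partial_{x_i}$. Choose homogeneous elements
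$f_1,\dots,f_\ell\in C$ of negative degree such that the matrix
$(\delta_i(f_j))$ is invertible over $k$.

For $s=(s_1,\dots,s_\ell)$ with $s_i\in\m$, let $g_s$ be the automorphism of
$S_A$ that sends each variable $z$ to $z+\sum_is_i\delta_i(z)$. Given
$\xi\in\Def_I(A)$, there is a unique $s$ such that $\xi'=g_s\xi$ kills all the
$f_j$. This follows by induction on the length of $A$. Indeed, changing $s$ by
a tuple $s'$ with $\m s'=0$ moves $g_s\xi$ by the tangent vector
$\pm\sum_is_i'\delta_i$, and $(\delta_i(f_j))$ is invertible. By uniqueness,
$\xi'$ depends naturally on $\xi$.

We claim that $\xi'\colon C\to A$ kills $C_v$ for every negative $v$. Let
$\fb\subset\m$ be the ideal generated by the images of these $C_v$. Define
$\delta\colon C\to\fb/\m\fb$ to be $\xi'$ in negative degrees and $0$ in all
other degrees. Then $\delta$ is a derivation at the point $I$. The Leibniz rule
is clear when one factor has degree $0$. When both factors have nonzero degree,
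both map into $\m$, and if their product has negative degree then one of them
maps into $\fb$. So both sides of the rule vanish.

Composing $\delta$ with any linear form on $\fb/\m\fb$ gives an element of
$\mathcal T^-$ that kills all the $f_j$, and so is zero. Hence $\fb=\m\fb$, and
$\fb=0$. This proves the claim.

Define $\xi''\colon C\to A$ to be $\xi'$ on $C_0$ and $0$ on $C_v$ for $v\ne0$.
For $v\ne0$ one of $\pm v$ is negative, so $\xi'(C_vC_{-v})=0$. Thus $\xi''$ is
a ring map, and it is a graded deformation of $I$. If $\xi$ is already graded,
then $s=0$ and $\xi''=\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
It remains to construct $\Def_I\to\Def_\eta$. By
Proposition~\ref{prop:retract} it suffices to define it on graded ideals
$I'\subset S_A$.

The component $I'_{(N,N)}$ is generated by a lift $\theta'$ of $\theta$.
Multiplication by $\theta'$ maps $S_A$ to $I'$ and is injective modulo $\m$, so
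it is split injective over $A$ in each degree. Hence
$(I'/\theta'S_A)_{\le(n,n)}$ is a graded lift of $(I/\theta S)_{\le(n,n)}$,
which is a shift of $(\Omega_2)_{\le D}$.

Since $T$ has finite length, $\Ext^i_S(T,S)=0$ for $i<4$. So
Lemma~\ref{lem:syz} applies to both sequences
\[
0\to\Omega_2\to F_1\to\Omega_1\to0,\qquad 0\to\Omega_1\to F_0\to T\to0 .
\]
Applying it twice gives a graded lift of $T_{\le D}=T$. This lift is well
defined up to isomorphism, and hence natural in $A$.
Proposition~\ref{prop:T} assigns to it a point of $\Def_\eta(A)$.

If $I'$ is the base change of $I_B$ along $\eta'$, we may use the base changes
of the inclusions $\Omega_2\subset F_1$ and $\Omega_1\subset F_0$ in
Lemma~\ref{lem:syz}. The lift of $T$ is then $T_B\otimes_{\eta'}A$, and the
point is $\eta'$.
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:four}]
Apply Theorem~\ref{thm:four} with $Y=\Spec\Z/p^e$ and $k=\F_p$. Take the
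matrices of the four variables acting on $S/I$. They lift to $\Z/p^e$, and
hence to every local ring in which $p^e=0$.

Conversely, suppose they lift to $A$. Take the subring generated by the entries
of the lifts, and localize it at the contraction of the maximal ideal of $A$.
This gives a Noetherian local ring $(A_0,\m_0)$ with residue field $\F_p$ that
maps to $A$. For each $j\geq1$, the lifted module over $A_0/\m_0^j$ is
generated by a lift of $1\in S/I$. So it defines an element of
$\Def_I(A_0/\m_0^j)$. By Theorem~\ref{thm:four}, $p^e\in\m_0^j$. Krull's
intersection theorem gives $p^e=0$ in $A_0$, and hence in $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
A tuple can be padded with zero matrices without affecting whether it lifts. So
(a) and (b) follow from the known case $d\le2$, Theorems~\ref{thm:odd}
and~\ref{thm:three}, and Corollary~\ref{cor:four} with $e=1$.

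For (c), only points of characteristic $p$ need an argument. Over an algebraic
closure of the residue field, such a point is a finite-dimensional module with
chosen generators. By Theorem~\ref{thm:three} the module lifts to an Artin
local ring $A$ in which $p\ne0$. Lifts of the generators still generate, by
Nakayama's lemma. So the local ring at the point maps to $A$, and $p$ is
nonzero in it. In particular, the singularity type of $\Spec\F_p$ does not
occur, even up to retraction.
\end{proof}

\end{document}
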